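# Logarithmic superdiffusion and Gaussian limits from a class of microscopic interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider finite-range exclusion processes with speed change on $\mathbb Z$ which preserve the Bernoulli measures, at a density where the second derivative of the flux $\varphi$ vanishes. There the Burgers nonlinearity is absent, and the cubic term which replaces it is marginal. At any fixed asymmetry, we show that the diffusivity is asymptotic to $C\sqrt{\log t}$, with $C$ an explicit multiple of $|\varphi'''|$, and that it converges when $\varphi'''=0$. In both cases the fluctuation field, followed along the characteristics on the time scale set by the diffusivity, converges in finite-dimensional distributions to an Ornstein–Uhlenbeck process. The estimates are uniform in the asymmetry and give the full crossover from the symmetric model. The proofs rest on a Boltzmann–Gibbs principle with a scale-dependent diffusivity.

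*Keywords:* driven lattice gas, superdiffusion, marginal nonlinearity, Green–Kubo formula, Boltzmann–Gibbs principle, fluctuations.

## 1. Introduction

The equilibrium fluctuations of a one-dimensional particle system with one conservation law are expected to be decided by its flux $\varphi(\rho)$. Reversible systems have no flux and belong to the Edwards–Wilkinson (EW) class, in which disturbances spread over distances $t^{1/2}$. When $\varphi''(\rho)\ne0$, they should spread over distances $t^{2/3}$, as in the Kardar–Parisi–Zhang (KPZ) class [3]. This is known for asymmetric simple exclusion [2].

Under weak asymmetry, the passage between the two classes is described by a stochastic Burgers equation. Bertini and Giacomin [4] derived it from simple exclusion. Gonçalves, Jara and Sethuraman [13] obtained energy solutions from a large class of interactions, and Gubinelli and Perkowski [14] proved uniqueness of the limit. The nonlinear term of the equation is proportional to $\varphi''(\rho)$. As noted in Remark 2.4 of [13], the limit is therefore Gaussian when $\varphi''(\rho)=0$. Such densities occur without any tuning of the rates, whenever the flux is neither convex nor concave. What happens there when the asymmetry is not weak?

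Formally, the normalized field should obey
$$\partial_t\mathcal Y=D\Delta\mathcal Y-\beta\nabla\mathcal Y^3+\sqrt{2D}\,\nabla\dot{\mathcal W},\tag{1.1}$$
with $\beta$ proportional to $\varphi'''(\rho)$. This equation is invariant under diffusive scaling, so it is outside the subcritical theories. Each dyadic scale should add an amount of order $\beta^2/D$ to the diffusivity, which leads to $D(t)\asymp\sqrt{\log t}$. The problem arose in the physics of the Toom interface [10, 11, 21]. For lattice gases, the best bounds we know are those of Quastel and Valkó [24]. In the Laplace transform sense, they place $D(t)$ between $\log\log t$ and $\log t$ when $\varphi'''(\rho)\neq0$, and show that it is bounded when $\varphi'''(\rho)=0$.

More is known about marginal models in two dimensions. Yau [28] proved the $(\log t)^{2/3}$ law for asymmetric exclusion up to subleading corrections. Superdiffusive limit theorems have been obtained for the Burgers equation [7] and for asymmetric exclusion [19], following a weak coupling result [6]. The exponent $1/2$ appears in the anisotropic KPZ equation, where it was proved up to subleading corrections in [5]. It also appears for a single particle in a divergence-free drift, where sharp results are available [1, 8].

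The main contribution of this article is to settle the one-dimensional problem for all finite-range, nondegenerate exclusion processes with Bernoulli invariant measures. We prove the $\sqrt{\log t}$ law with its constant, which depends on the rates only through $\varphi'''(\rho)$ (Theorem 2.1). We also prove that the fluctuation field has a Gaussian limit (Theorem 2.2). When $\varphi''(\rho)=\varphi'''(\rho)=0$, the same theorems place the system in the EW class at full asymmetry. No smallness, attractiveness or duality is assumed, and the symmetric part need not be gradient.

We now comment on the argument. The Boltzmann–Gibbs principle of [13] estimates errors with the Dirichlet form of the symmetric process. Here that is too costly, because the small scales have already produced a large diffusivity. We therefore remove from the current its cubic projection at a scale $m$, and write the remainder as the generator applied to a local corrector, in the spirit of [17, 26]. The corrector defines a diffusivity $\mu(m)$, and we follow its growth in $m$, as is done for one particle in [1, 8].

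The new point is the construction of this corrector. Expand an observable in products of occupation variables, and consider the rightmost site of a product. We show that its velocity differs from the characteristic velocity by an operator of relative size $\sqrt{\log r}$ on scale $r$, *whatever the degree of the product*. The exponential weights of Davies [9] then give locality in the moving frame, akin to the cutoff estimate of [15]. Widman's hole-filling argument [27] gives decay of the corrector with exponent $c/\sqrt{\log r}$. This exponent is small, but it suffices to homogenize within $(\log m)^{3/5}$ dyadic scales, over which the diffusivity hardly changes. For reversible systems, quantitative correctors were constructed by a different method in [12].

The article is organized as follows. Section 2 gives the assumptions, results and examples. Section 3 states the three main estimates and deduces the results from them. The Boltzmann–Gibbs principle is proved in Section 4, and the locality and decay estimates in Section 5.

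## 2. Abstract framework, results and models

### 2.1. Notation and assumptions

Let $\Omega=\{0,1\}^{\mathbb Z}$, with shifts $\tau_x$. Fix $R\ge1$. A bond is a pair $b=\{x,y\}$ with $0<y-x\le R$. Let $\eta^b$ be the configuration with the two occupations in $b$ exchanged, and put $\nabla_bf(\eta)=f(\eta^b)-f(\eta)$.

*Dynamics.* The exchange rates $c_b\ge0$ satisfy the following.

**(R1)** $c_{b+x}=\tau_xc_b$, and $c_b$ depends only on sites within distance $R$ of $b$.

**(R2)** There is a local function $u$ with $\sum_{y=1}^R\big(c_{\{0,y\}}(\eta)-c_{\{0,y\}}(\eta^{\{0,y\}})\big)=\tau_1u-u$.

**(R3)** $c_{\{0,1\}}(\eta)+c_{\{0,1\}}(\eta^{\{0,1\}})>0$ whenever $\eta_0\ne\eta_1$.

For $a\in[-1,1]$, define
$$L_a=\sum_bc^a_b\nabla_b,\qquad c^a_b(\eta)=\tfrac{1+a}2c_b(\eta)+\tfrac{1-a}2c_b(\eta^b).$$
Condition (R2) expresses the invariance of the Bernoulli measures $\nu_\rho$, on $\mathbb Z$ and on large rings. The adjoint of $L_a$ is $L_{-a}$. Thus $L_1$ is the given process and $a$ measures the asymmetry.

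*Flux.* The mean current under $L_a$ is $a\varphi(\rho)$, where
$$\varphi(\rho)=\sum_{y=1}^Ry\,E_{\nu_\rho}\big[c_{\{0,y\}}(\eta_0-\eta_y)\big].$$
We fix $\rho\in(0,1)$ such that

**(F)** $\varphi''(\rho)=0$.

The process always starts from $\nu_\rho$. Set
$$\chi=\rho(1-\rho),\qquad \xi_x=\frac{\eta_x-\rho}{\sqrt\chi},\qquad v=a\varphi'(\rho),\qquad\beta=\frac{a\chi\varphi'''(\rho)}6 .$$

*Diffusivity.* Define
$$\Sigma_a(t)=\sum_x(x-vt)^2\,\mathbb E[\xi_x(t)\xi_0(0)],\qquad D_a(\lambda)=\frac{\lambda^2}2\int_0^\infty e^{-\lambda t}\Sigma_a(t)\,dt .$$

### 2.2. Results

**Theorem 2.1 (Diffusivity).** *Assume (R1)–(R3) and (F), and let $a\in[0,1]$.*

*(i) If $\beta\ne0$, then as $\lambda\downarrow0$ and $t\uparrow\infty$,*
$$D_a(\lambda)^2=\frac{\sqrt3}\pi\beta^2\log\frac1\lambda+O\Big(\log^{4/5}\frac1\lambda\Big),\qquad \frac{\Sigma_a(t)}{2t}\sim\Big(\frac{\sqrt3}\pi\beta^2\log t\Big)^{1/2}.$$

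*(ii) If $\beta=0$, then $D_a(\lambda)$ and $\Sigma_a(t)/2t$ converge to the same limit $D_a(0)\in(0,\infty)$.*

*(iii) If $a$ and $\lambda$ both tend to zero, at any relative speed, then*
$$D_a(\lambda)^2\sim D_0(0)^2+\frac{\sqrt3}\pi\beta^2\log\frac1\lambda .$$

Let now $a=a_n\in[0,1]$ be any sequence, for instance a constant one. Put $D_n=D_{a_n}(n^{-2})$, and for Schwartz functions $H$ define
$$\mathcal Y^n_t(H)=\frac1{\sqrt n}\sum_xH\Big(\frac{x-vs}n\Big)\xi_x(s),\qquad s=\frac{tn^2}{D_n}.$$

**Theorem 2.2 (Gaussian fluctuations).** *Under the same assumptions, the finite-dimensional distributions of $\mathcal Y^n$ converge to those of the solution of*
$$\partial_t\mathcal Y=\Delta\mathcal Y+\sqrt2\,\nabla\dot{\mathcal W}$$
*started from standard white noise.*

**Remark 2.3.**

1. For fixed $\beta\neq0$, the space and time scales are $n$ and $n^2/\sqrt{\log n}$. Disturbances spread over distances $t^{1/2}(\log t)^{1/4}$.
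2. By (iii), the asymmetry first matters at $a_n\asymp(\log n)^{-1/2}$. The corresponding threshold in [13], for $\varphi''\ne0$, is $n^{-1/2}$.
3. We do not prove tightness in path space, and we do not treat zero-range processes or nonproduct invariant measures.

### 2.3. Model 1: Exclusion with speed change

Take $R=1$ and
$$c_{\{0,1\}}=\eta_0(1-\eta_1)\big[1+\alpha(\eta_{-1}+\eta_2)\big],\qquad\alpha>-1/2 .$$
These are the rates of [13, Section 2.5] at infinite temperature. The flux is $\varphi(\rho)=\rho(1-\rho)(1+2\alpha\rho)$. If $\alpha>1/2$ or $\alpha<-1/4$, then (F) holds at $\rho=(2\alpha-1)/6\alpha$, and $\beta=-2a\alpha\chi$. For example, the totally asymmetric model with $\alpha=1$ has the $\sqrt{\log t}$ law at density $1/6$.

### 2.4. Model 2: An asymmetric system in the EW class

Let $\pi(\eta)=\eta_{-2}\eta_{-1}+\eta_{-1}\eta_2+\eta_2\eta_3$, one of the constraints in [13, Section 2.4]. Allow only nearest-neighbor exchanges, with
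$$c_{\{0,1\}}=1+\eta_0(1-\eta_1)\big[\pi(\eta)+\pi(1-\eta)\big].$$
Then $\varphi(\rho)=6\big(\frac1{16}-(\rho-\frac12)^4\big)$. At $\rho=1/2$, Theorems 2.1(ii) and 2.2 apply for every asymmetry.

## 3. Proofs-outline

We write $L=L_a$, with semigroup $P_t$ and resolvent $R_\lambda$, and $D=D_a$. All constants are uniform in $a\in[-1,1]$, so the estimates apply also to $L^*$. When a large scale $m$ is under discussion, a quantity is *negligible* if it is $O(m^{-\omega})$ for every $\omega$. We write $\delta_m$ for any quantity which is $O((\log m)^{-\omega})$ for every $\omega$.

### 3.1. Kernels and the Green–Kubo formula

The products $\xi_A=\prod_{x\in A}\xi_x$ form an orthonormal basis of $L^2(\nu_\rho)$. We identify $f=\sum_Af(A)\xi_A$ with its kernel. We call $|A|$ the degree and $\mathsf d(A)=\max A-\min A$ the diameter. Functions of $\mathsf d$ act on kernels by multiplication. Let
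$$\mathcal D(f)=\sum_x\|\nabla_{\{x,x+1\}}f\|^2=\sum_{A,x}|f(A^{x,x+1})-f(A)|^2,\qquad\|f\|_{1,\lambda}^2=\lambda\|f\|^2+\mathcal D(f),$$
and let $\|\cdot\|_{-1,\lambda}$ be the dual norm. By (R1) and (R3), the Dirichlet form $\mathcal D_S$ of $L$ is comparable to $\mathcal D$. Hence $\|R_\lambda f\|_{1,\lambda}\le C\|f\|_{-1,\lambda}$.

Let $\mathcal H$ be the completion of the local functions under $\langle\!\langle f,g\rangle\!\rangle=\sum_x\operatorname{Cov}(\tau_xf,g)$. It is the $\ell^2$ space of nonempty finite sets modulo translation. We denote by $[f]$ the representative of $f$ whose kernel lives on sets with $\min A=0$. Its norms in $\mathcal H$ and in $L^2(\nu_\rho)$ agree. We use the same notation for $\mathcal D$ and $\|\cdot\|_{\pm1,\lambda}$ on $\mathcal H$, where they are taken per site.

Put $\sigma_n(f)=\sum_{|A|=n}f(A)$. Since
$$E_{\nu_{\rho'}}f=\sum_n\sigma_n(f)\big((\rho'-\rho)/\sqrt\chi\big)^n,$$
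invariance gives $\sigma_n(Lf)=\sigma_n(L^*f)=0$. The current $j$ satisfies $L\xi_0=\tau_{-1}j-j$, and
$$\sigma_1(j)=v,\qquad\sigma_2(j)=0,\qquad\sigma_3(j)=\beta .\tag{3.1}$$
Let $\hat j=j-Ej-v\xi_0$, and let $\hat j^*$ be the same function for $L^*$.

With the formal sum $\mathsf x=\sum_yy\xi_y$ and $d_0=\mathcal D_S(\mathsf x)$, the Green–Kubo formula [24, 25] reads
$$D(\lambda)=d_0-\langle\!\langle\hat j^*,R_\lambda\hat j\rangle\!\rangle=\lambda\|R_\lambda\hat j\|^2+\mathcal D_S(\mathsf x+R_\lambda\hat j).\tag{3.2}$$
The second equality follows from $2\mathcal D_S(\mathsf x,f)=-\langle\!\langle\hat j+\hat j^*,f\rangle\!\rangle$. Since $\mathcal D(\mathsf x+f)=\mathcal D(\mathsf x)+\mathcal D(f)$, there is $c_1>0$ with $D(\lambda)\ge c_1$.

Fix a smooth, even, nonzero $\theta\ge0$ supported in $[-\frac12,\frac12]$. Let $\theta_m(x)$ be proportional to $\theta(x/m)$, with sum one. Define
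$$q_m=C_m\sum_{x,y,z\text{ distinct}}\theta_m(x)\theta_m(y)\theta_m(z)\xi_x\xi_y\xi_z,\qquad w_m=\hat j-\beta q_m,$$
where $C_m=1+O(1/m)$ is chosen so that $\sigma_3(q_m)=1$. Then $\sigma_n(w_m)=0$ for $n\le3$.

**Lemma 3.1.** *Let $f\in\mathcal H$ have no component of degree one.*

*(a) $\|1_{\mathsf d\le r}f\|^2\le Cr\|f\|\,\mathcal D(f)^{1/2}$. On a ring of size $N\ge10r$, functions with no component of degree at most one satisfy $\|1_{\mathsf d\le r}f\|^2\le CrN\|f\|^2_{1,N^{-2}}$.*

*(b) If $f$ has only components of degree at least four, then $\|\mathsf d^{-1}f\|^2\le C\mathcal D(f)$.*

*(c) If $f$ has diameter at most $r$ and $\sigma_2(f)=\sigma_3(f)=0$, then $\|f\|_{-1,\lambda}\le Cr\|f\|$.*

*(d) $\|q_m\|\le C/m$ in $\mathcal H$, and $\|q_m\|_{-1,\lambda}^2\le C\log(2+1/\lambda m^2)$.*

*Proof.* Freeze all but the last $i$ points of a set. Their gaps range over $\mathbb N^i$, and the moves of these points control the nearest-neighbor Dirichlet form there.

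For (a), take $i=1$ and use $\sup|u|^2\le2\|u\|\|\nabla u\|$, or its version on an interval of length $N/4$. For (b), take $i=3$ and use Hardy's inequality in three dimensions. For (c), use (b) in degrees at least four. In degrees two and three, use the Poincaré inequality on an interval and on a triangle of size $r$.

The kernel of $q_m$ is $O(m^{-2})$ on a triangle of size $m$. So (d) is the standard planar estimate for the mean of a function over a region of that size. ∎

Telescoping over dyadic scales, (c) and (d) give, for small $\lambda$,
$$\|w_m\|_{-1,\lambda}\le C\log m,\qquad\|\hat j\|_{-1,\lambda}\le C\log(1/\lambda).\tag{3.3}$$

### 3.2. Correctors

The next two estimates are proved in Section 5.

**Proposition 3.2 (Locality).** *Let $f$ be supported in $[-r,r]$, with $\|f\|\le1$, and let $t\le r^2$. Let $\Pi_{t,y}$ be conditional expectation on the sites in $[-vt-y,-vt+y]$. Then*
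$$\|(1-\Pi_{t,y})P_tf\|\le Cr^Ce^{-y/r}.\tag{3.4}$$
*On a ring of size at least $r\log^3r$, the semigroup applied to $f$ differs negligibly from $\Pi_{t,r\log^2r}P_tf$.*

*If $f\in\mathcal H$ has diameter at most $\lambda^{-1/2}$ and $\lambda$ is small, then for every $\omega$,*
$$\|1_{\mathsf d>x}R_\lambda f\|\le C_\omega x^{-\omega}\|f\|\qquad\text{for }x\ge\lambda^{-1/2}\log^5(1/\lambda).\tag{3.5}$$

Define
$$Z_m=\exp\big((\log m)^{3/5}\big),\qquad\lambda_m=(mZ_m)^{-2},\qquad m'=\big\lceil\lambda_m^{-1/2}\log^5(1/\lambda_m)\big\rceil .$$

**Proposition 3.3 (Decay).** $\lambda_m\|R_{\lambda_m}w_m\|^2=\delta_m$.

By (3.5), $\sigma_n(R_{\lambda_m}w_m)$ is well defined for $n\le3$, and it vanishes. Restrict the kernel of $R_{\lambda_m}w_m$ to $\mathsf d\le m'$. Correct it by negligible multiples of $\xi_0\xi_1$ and $\xi_0\xi_1\xi_2$, so that these functionals still vanish. Call the result $F=[F]$. It is a local function supported in $[0,m']$, and
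$$(\lambda_m-L)F=w_m+\text{negligible in }\mathcal H,\qquad\|F\|\le m',\qquad\mathcal D(F)\le C\log^2m,\qquad m'\lambda_m\|F\|=\delta_m .\tag{3.6}$$
The *diffusivity at scale $m$* is
$$\mu(m)=d_0-\langle\!\langle\hat j^*,R_{\lambda_m}w_m\rangle\!\rangle .$$
By (3.3), $|\mu(m)|\le C\log^2m$.

**Lemma 3.4.** *For $m^{-3}\le\lambda\le\lambda_m$ and $m_1=m/Z_m^2$,*
$$D(\lambda)=\mu(m)+\beta^2\langle\!\langle q_{m_1},R_\lambda q_m\rangle\!\rangle+\delta_m .$$

*Proof.* For $m^{-4}\le\lambda\le\lambda_m$, (3.6) and Lemma 3.1(c) give
$$\|R_\lambda w_m-F\|_{1,\lambda}\le Cm'\lambda_m\|F\|+\delta_m=\delta_m .$$
With (3.2) and (3.3), this shows that $D(\lambda)=\mu(m)-\beta\langle\!\langle\hat j^*,R_\lambda q_m\rangle\!\rangle+\delta_m$.

Now write $\hat j^*=w^*_{m_1}-\beta q_{m_1}$, and let $F^*$ be the corrector for $L^*$ at scale $m_1$. The same estimate for $L^*$ gives
$$|\langle\!\langle w^*_{m_1},R_\lambda q_m\rangle\!\rangle|\le\|F^*\|\|q_m\|+\delta_m\le Cm_1'/m+\delta_m=\delta_m .\qquad∎$$

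### 3.3. A generalized Boltzmann–Gibbs principle

Consider a ring of size $N$. Write $Z=Z_N$, $h=\log Z$, $\epsilon=(\log N)^{-1/5}$ and $\|\cdot\|_{\pm1}=\|\cdot\|_{\pm1,N^{-2}}$. For a local $f$ and $k\in(2\pi/N)\mathbb Z$, let
$$f_k=N^{-1/2}\sum_xe^{-ikx}\tau_xf,\qquad X_k=(\xi_0)_k .$$
If $f=[f]$ has diameter below $N/3$, then $\|f_k\|=\|f\|$.

On the eigenspace $\tau_1g=e^{iP}g$, $P\in(-\pi,\pi]$, define $\mathcal L=L+ivP$. This is the generator in the moving frame. The added term is skew-adjoint, and acts as a derivation on products with small momenta. Put $\mathcal R_\lambda=(\lambda-\mathcal L)^{-1}$.

Let $\mathcal P(p,\kappa)$ be the polynomials of degree at most $p$ in the variables $X_k$, $|k|\le Z^\kappa/N$. We also regard these variables as standard Gaussians with $X_{-k}=\overline{X_k}$. The Gaussian inner product and norm are denoted $(\cdot,\cdot)$ and $|\cdot|$. Let $\partial_k=\partial/\partial X_k$ and
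$$\mathsf L_0=\sum_kk^2(\partial_k\partial_{-k}-X_k\partial_k),\qquad|G|_{\pm1}^2=\big(G,(N^{-2}-\mathsf L_0)^{\pm1}G\big).$$

Cumulants of the $X_k$ of order at least three are $O(N^{-1/2})$ under $\nu_\rho$. Hence, on $\mathcal P(p,\kappa)$,
$$|\langle G,G'\rangle-(G,G')|\le Z^CN^{-1/2}|G||G'|,\qquad\|G\|_{-1}\le C|G|_{-1}.\tag{3.7}$$
For the second bound, put $H=(N^{-2}-\mathsf L_0)^{-1}G$. By Taylor's formula, the symmetric exclusion generator applied to $H$ is $\mathsf L_0H$, up to an error of norm $Z^CN^{-5/2}|H|$.

For $NZ^{-\kappa}\le m\le N$, define the Wick polynomial
$$Q_{m,k}=\frac1N\sum_{\substack{k_1+k_2+k_3=k\\|k_i|\le Z/m}}\ \prod_{i=1}^3\hat\theta_m(k_i)\ {:}X_{k_1}X_{k_2}X_{k_3}{:}\ ,$$
where $\hat\theta_m(k)=\sum_xe^{ikx}\theta_m(x)$. Then, for every $\omega$,
$$\|(q_m)_k-Q_{m,k}\|\le C_\omega Z^{-\omega}/N .\tag{3.8}$$
Indeed, with $U=\sum_x\theta_m(x)\xi_x$, the function $q_m$ differs from $U^3-3U\sum_x\theta_m(x)^2$ by $O(m^{-2})$ in $L^2$, and $\hat\theta_m$ decays rapidly beyond $1/m$.

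**Theorem 3.5 (Boltzmann–Gibbs principle).** *Fix $p,\kappa,\omega$. Let $\kappa'$ be sufficiently large, and put $m=NZ^{-\kappa'}$. For $G\in\mathcal P(p,\kappa)$, the polynomial*
$$\mathsf AG=-\sum_kik\,Q_{m,k}\,\partial_kG\ \in\mathcal P(p+2,\kappa'+1)$$
*satisfies $|\mathsf AG|_{-1}\le C\sqrt h\,|G|_1$. Moreover, for large $N$, there is a function $\widetilde G$ with*
$$\|\widetilde G-G\|\le Z^{-\omega}|G|,\qquad\big\|\mathcal L\widetilde G-\mu(m)\mathsf L_0G-\beta\mathsf AG\big\|_{-1}\le\delta_N|G|_1 .$$

This is proved in Section 4. It is useful once $\mu(m)$ is known to be at least of the order
$$K(m)=1+|\beta|\sqrt{\log m}.$$

**Proposition 3.6.** *Fix $p,\kappa$ and $c_*>0$. There is $\kappa''>\kappa$ with the following property. Suppose that $N$ is large, and that $\mu(m)\ge c_*K(m)$ for $NZ^{-\kappa''}\le m\le NZ^{-\kappa}$. Then there is a scale $\bar m$ in this range such that, with $\bar\mu=\mu(\bar m)$, the following holds. For $\phi,\phi'\in\mathcal P(p,\kappa)$, $Z\le\lambda N^2\le Z^\kappa$ and $G_0=(\lambda-\bar\mu\mathsf L_0)^{-1}\phi$,*
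$$\big|\langle\phi',\mathcal R_\lambda\phi\rangle-(\phi',G_0)\big|\le C\epsilon\,\bar\mu^{-1}|\phi'|_{-1}|\phi|_{-1},\tag{3.9}$$
$$\lambda\|\mathcal R_\lambda\phi-G_0\|\le C\epsilon|\phi| .\tag{3.10}$$

*Proof.* Apply Theorem 3.5 four times, with $\omega$ large, at successively smaller scales $\bar m=m_0>m_1>m_2>m_3$. Write $\mu_i=\mu(m_i)$, and let $\mathsf A_i$ be the operator at scale $m_i$. Starting from $\phi_0=\phi$, define
$$G_i=(\lambda-\mu_i\mathsf L_0)^{-1}\phi_i,\qquad\phi_{i+1}=\beta\mathsf A_iG_i .$$
Since $\lambda\ge\mu_iN^{-2}$, the spectral theorem gives
$$|G_i|_1\le\mu_i^{-1}|\phi_i|_{-1},\qquad\lambda|G_i|^2\le\mu_i^{-1}|\phi_i|_{-1}^2,\qquad|G_0|_1^2\le(\lambda\bar\mu)^{-1}|\phi|^2 .$$
Also $|\beta|\sqrt h/\mu_i\le C\epsilon$ and $\sqrt h=\epsilon^{-3/2}$. Therefore
$$|G_i|_1\le C\epsilon^i|G_0|_1,\qquad\lambda|G_i|\le C\epsilon|\phi|\quad(i\ge1),\qquad|\phi_4|_{-1}\le C\epsilon^{3/2}|G_0|_1 .$$

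By Theorem 3.5, $(\lambda-\mathcal L)\widetilde G_i=\phi_i-\phi_{i+1}$, up to an error of $\|\cdot\|_{-1}$ norm $\delta_N|G_i|_1$. Summing,
$$\mathcal R_\lambda\phi=\sum_{i=0}^3\widetilde G_i+\mathcal R_\lambda\psi,\qquad\|\psi\|_{-1}\le C\epsilon|G_0|_1 .$$
We may replace $\widetilde G_i$ by $G_i$, because $\omega$ is large. Pairing with $\phi'$ and using (3.7) gives (3.9). The bound $\lambda^{1/2}\|\mathcal R_\lambda\psi\|\le C\|\psi\|_{-1}$ gives (3.10). ∎

### 3.4. Flow of the diffusivity: Proof of Theorem 2.1

Put $\gamma_0=\sqrt3/\pi$. In this subsection, $h=(\log m)^{3/5}$ and $\epsilon=(\log m)^{-1/5}$. These are asymptotic to their values on the rings used below.

**Lemma 3.7.** *Fix $\kappa$ and $c_*>0$. Let $m$ be large, and suppose that $\mu\ge c_*K$ on $[\sqrt m,m/2]$. Then, for $\lambda,\lambda'\in[\lambda_mZ_m^{-\kappa},\lambda_m]$,*
$$\langle\!\langle q_m,R_\lambda q_m\rangle\!\rangle\le Ch/K(m),\qquad|D(\lambda)-\mu(m)|\le C\epsilon^2K(m),\tag{3.11}$$
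$$D(\lambda')^2-D(\lambda)^2=\gamma_0\beta^2\log(\lambda/\lambda')+O(\beta^2\epsilon h)+\delta_m .\tag{3.12}$$

*Proof.* Take $N=\lceil mZ_m^{\kappa+3}\rceil$, and let $m_1$ be $m$ or $m/Z_m^2$. By (3.5), a negligible truncation of $R_\lambda q_m$ can be placed on the ring. With (3.8), this gives
$$\langle\!\langle q_{m_1},R_\lambda q_m\rangle\!\rangle=\langle Q_{m_1,0},\mathcal R_\lambda Q_{m,0}\rangle+\delta_m .$$
Both polynomials have $|\cdot|_{-1}^2\le Ch$. By (3.9), the right side equals
$$\frac6{N^2}\sum_{k_1+k_2+k_3=0}\frac{\prod_i\hat\theta_m(k_i)\hat\theta_{m_1}(k_i)}{\lambda+\bar\mu(k_1^2+k_2^2+k_3^2)}+O\Big(\frac{\epsilon h}{\bar\mu}\Big).$$
The ellipse $k_1^2+k_2^2+(k_1+k_2)^2\le t$ has area $\pi t/\sqrt3$. Comparing the sum with an integral, we obtain
$$\langle\!\langle q_{m_1},R_\lambda q_m\rangle\!\rangle=\frac{\gamma_0}{2\bar\mu}\Big(\log\frac1{\lambda m^2}+O(\epsilon h)\Big).\tag{3.13}$$

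Since $\beta^2h\le\epsilon^2K(m)^2$, Lemma 3.4 now gives (3.11). The same argument at the scale $\bar m$, with a larger $\kappa$, shows that $D(\lambda)$ and $D(\lambda')$ both equal $\bar\mu(1+O(\epsilon^2))$. Finally, compute $D(\lambda')-D(\lambda)$ from Lemma 3.4 and (3.13), and multiply by $D(\lambda')+D(\lambda)$. ∎

We add up (3.12) in steps $\lambda'=\lambda_m/Z_m$. As long as the hypothesis of the lemma holds at the scales involved,
$$D(\lambda)^2=D(\lambda_0)^2+\gamma_0\beta^2\log\frac{\lambda_0}\lambda+O\Big(\beta^2\log^{4/5}\frac1\lambda\Big)+o_{\lambda_0}(1),\qquad\lambda\le\lambda_0 .\tag{3.14}$$
The last term tends to zero with $\lambda_0$, uniformly in $\lambda$ and $a$.

**Lemma 3.8.** *There is $c_*>0$ such that $\mu(m)\ge c_*K(m)$ for all large $m$, uniformly in $a\in[0,1]$.*

*Proof.* If $\varphi'''(\rho)=0$, then $\mu(m)=D(\lambda_m)\ge c_1$. Suppose $\varphi'''(\rho)\ne0$.

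*Step 1: small asymmetry.* Take $c_*=\frac14\min(c_1,\sqrt{\gamma_0})$ and fix a large $m_*$. By definition and (3.3),
$$|\mu(m)-D(\lambda_m)|\le C|\beta|\log^2m .$$
So there is $a_0>0$ such that, for $a\le a_0$, we have $\mu\ge c_*K$ on $[\sqrt{m_*},m_*]$. We take $a_0$ so small that $\beta^2\log(1/\lambda_{m_*})$ is also small.

Suppose that $\mu\ge c_*K$ on $[\sqrt{m_*},M]$, and let $m_*\le m\le2M$. Then (3.14) applies with $\lambda_0=\lambda_{m_*}$, and gives
$$D(\lambda_m)^2\ge\tfrac12\big(c_1^2+\gamma_0\beta^2\log m\big)\ge4c_*^2K(m)^2 .$$
By (3.11), $\mu(m)\ge c_*K(m)$. The claim for $a\le a_0$ follows by induction.

*Step 2: $a\ge a_0$.* We use the resolvent comparison of [16, 23]. Write $L_a=S+aT$ and $\|f\|_{(a)}^2=\langle\!\langle f,(\lambda-L_a)^{-1}f\rangle\!\rangle$. On a finite ring, the symmetric part of the matrix $(\lambda-L_a)^{-1}$ is
$$\big(\lambda-S+a^2T^*(\lambda-S)^{-1}T\big)^{-1}.$$
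Let the ring grow, using (3.5). It follows that $\|f\|_{(a)}$ is nonincreasing in $a$, and that $a\|f\|_{(a)}$ is nondecreasing.

Write $\hat j=j^S+aj^T$. All $\sigma_n(j^S)$ vanish, so $\|j^S\|_{-1,\lambda}\le C$ by Lemma 3.1(c). By (3.2),
$$D_a(\lambda)^{1/2}=a\|j^T\|_{(a)}+O(1).$$
Hence Step 1 gives $D_a(\lambda_m)\ge c\sqrt{\log m}$.

Next, take $\lambda=\lambda_m$ in Lemma 3.4. Using Lemma 3.1(d), and then (3.11) at $a_0$,
$$|D_a(\lambda_m)-\mu(m)|\le C\sqrt h\,\|q_m\|_{(a)}+\delta_m\le C\sqrt h\,\|q_m\|_{(a_0)}+\delta_m\le C(\log m)^{7/20}.$$
This is $o(\sqrt{\log m})$. The lemma follows, with a smaller $c_*$. ∎

*Proof of Theorem 2.1.* By Lemma 3.8, (3.14) holds for all small $\lambda_0$, uniformly in $a$. This gives the statements on $D_a(\lambda)$ in (i) and (ii). For fixed $\lambda_0$, the resolvent identity and (3.5) show that $D_a(\lambda_0)\to D_0(\lambda_0)$ as $a\downarrow0$. Then (iii) follows from (3.14) on sending $\lambda_0$ to zero last.

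It remains to pass to $\Sigma=\Sigma_a$. This is the variance per site of the centered integrated current [25], which has stationary increments. Thus
$$\big|\sqrt{\Sigma(t+s)}-\sqrt{\Sigma(t)}\big|\le\sqrt{\Sigma(s)},\qquad\sqrt{\Sigma(s)}\le\sqrt{\Sigma(t)}+\sqrt{\Sigma(t+s)} .$$
Averaging the second inequality over $t\in[0,s]$ gives $\Sigma(s)\le CsD(1/s)$.

Consequently, the functions $u\mapsto\Sigma(tu)/(2tD(1/t))$ are locally equicontinuous and bounded by $Cu(1+u)$. Their Laplace transforms at $z$ equal $z^{-2}D(z/t)/D(1/t)$, which tends to $z^{-2}$. They therefore converge to $u$, and we take $u=1$. ∎

### 3.5. Identification of the limit: Proof of Theorem 2.2

Let $\phi$ be a product of variables $n^{-1/2}\sum_xH_i(x/n)\xi_x$, with $H_i$ smooth and compactly supported. Place it on the ring of size $N=\lceil nZ_n^2\rceil$ and discard the modes $|k|>Z_n/n$. This changes it by $o(1)$ in $L^2$.

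Apply Proposition 3.6 with $\kappa=6$ and $\lambda=D_n/n^2$. By (3.11), $\bar\mu/D_n\to1$. Put
$$\phi_s=e^{s\bar\mu\mathsf L_0}\phi,\qquad\psi_s=\mathcal R_\lambda(\lambda-\bar\mu\mathsf L_0)\phi_s .$$
Smoothness of the $H_i$ gives $|(\lambda-\bar\mu\mathsf L_0)^i\phi_s|\le C\lambda^i$ for $i\le2$. By (3.10),
$$\|\psi_s-\phi_s\|\le C\epsilon,\qquad\|\partial_s\psi_s-\bar\mu\mathsf L_0\phi_s\|\le C\epsilon\lambda .$$
Also $\mathcal L\psi_s=\lambda(\psi_s-\phi_s)+\bar\mu\mathsf L_0\phi_s$. Duhamel's formula yields
$$\|e^{s\mathcal L}\phi-\phi_s\|\le C\epsilon(1+\lambda s).$$

Here $e^{s\mathcal L}\phi$ is the ring semigroup applied to $\phi$ with its test functions moved by $vs$. Take $s=t/\lambda$. By Proposition 3.2, we may replace the ring semigroup by the one on $\mathbb Z$. By Mehler's formula, $\phi_s$ is, up to $o(1)$ in $L^2$, the time-$t$ Ornstein–Uhlenbeck transform of $\phi$, evaluated at $\mathcal Y^n_0$.

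We have shown that conditional expectations of polynomials in $\mathcal Y^n_t$ converge in $L^2$ to their Ornstein–Uhlenbeck counterparts. The estimate is uniform under shifts of the test functions. It extends to Schwartz functions by approximation, since the $\mathcal Y^n_t(H)$ have bounded moments of all orders.

Apply this successively, starting from the last time and using the Markov property, and finish with the central limit theorem for $\nu_\rho$. All mixed moments converge to the Gaussian ones, which proves the theorem. ∎

## 4. Proof of the generalized Boltzmann–Gibbs principle

We normalize $|G|=1$, so that $|G|_1\ge1/N$. Let $F$ be the corrector (3.6) at the scale $m=NZ^{-\kappa'}$. Write $\mu=\mu(m)$ and $s=\lceil NZ^{-\kappa'/4}\rceil$. Unless stated otherwise, $|k|,|l|\le Z^\kappa/N$.

The notation $x\prec y$ means that $|x|\le Z^{C-c\kappa'}y$ for large $N$, with $C,c>0$ independent of $\kappa'$. For example, $m'\prec s\prec N$. An error $f$ is admissible in Theorem 3.5 if $\|f\|_{-1}\prec N^{-1}$. This holds in particular if $\|f\|\prec N^{-2}$.

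### 4.1. The Gaussian estimate

**Lemma 4.1.** $|\mathsf AG|_{-1}\le C\sqrt h\,|G|_1$.

*Proof.* We have $X_k=\partial_k^*+\partial_{-k}$, and Wick products are normally ordered. Thus, for $H$ of degree at most $p+2$, $(H,\mathsf AG)$ is a combination, for $0\le i\le3$, of sums
$$\frac1N\sum_P\ \sum_{\substack{k_1+\dots+k_i=P\\l_1+\dots+l_{4-i}=P}}l_1\,\big(\partial_{k_1}\cdots\partial_{k_i}H,\ \partial_{l_1}\cdots\partial_{l_{4-i}}G\big).$$
The summands carry factors $\hat\theta_m$ in the $k_j$, and in $l_2,\dots,l_{4-i}$.

Suppose first that the factors in the $l_j$ equal one. By symmetry, $l_1$ can be replaced by $P/(4-i)$, and the term $i=0$ vanishes. For the other terms, apply the Schwarz inequality with weights $N^{-2}+\sum k_j^2$ and $N^{-2}+\sum l_j^2$. The sums
$$I_i(P)=\sum_{k_1+\dots+k_i=P,\ |k_j|\le Z/m}\Big(N^{-2}+\sum_jk_j^2\Big)^{-1}$$
satisfy $I_1\le P^{-2}$, $I_2\le CN/|P|$ and $I_3\le CN^2h$. Hence $N^{-1}|P|(I_iI_{4-i})^{1/2}\le C\sqrt h$, and the sums are at most $C\sqrt h\,|H|_1|G|_1$.

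In truth $\hat\theta_m(l_j)=1+O(Z^{\kappa-\kappa'})$. Treat the $k_j$ as above, and use that there are at most $Z^C$ values of the $l_j$. The resulting correction is $\prec|H|_1|G|_1$. ∎

### 4.2. Products and block estimates

All functions in this section are bounded by $N^C$. For $F$, write
$$[f]=\sum_x\tau_{-x}\big(E[f\mid\eta_{\ge x}]-E[f\mid\eta_{>x}]\big).$$
For $f=P_tw_m$, the finite speed of propagation [18] bounds the sum of the supremum norms by $C(m+t)\|w_m\|_\infty$. The truncation in diameter is a conditional expectation. The other functions arise from polynomials and $F$ by polynomially many exchanges, shifts and conditional expectations, or by inverting the exclusion generator in a block, whose mixing time is polynomial.

**Lemma 4.2.** *Let $\|f\|_\infty\le N^C$. If $\Psi$ has degree at most $p$, then for every $\omega$,*
$$\|\Psi f\|\le C_\omega(\log N)^{p/2}\|\Psi\|\,(\|f\|+N^{-\omega}).$$
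*If $\Psi$ is a monomial in $\mathcal P(p,\kappa)$, then $\|\Psi f\|_{-1}\le Z^C\|f\|_{-1}$, up to a negligible error.*

*Proof.* Hypercontractivity [20, Chapter 10] gives $\|\Psi\|_{L^r}\le(Cr)^{p/2}\|\Psi\|$. Take $r=\log N$, apply Hölder's inequality, and interpolate $f$ between $L^2$ and $L^\infty$.

For the second claim, truncate each $X_k$ at modulus $\log N$. By Hoeffding's inequality, this changes $\Psi f$ negligibly. The truncated monomial $\bar\Psi$ satisfies $|\bar\Psi|\le Z^C$ and $\sum_b|\nabla_b\bar\Psi|^2\le Z^CN^{-2}$. So multiplication by $\bar\Psi$ has norm at most $Z^C$ for $\|\cdot\|_1$, and by duality for $\|\cdot\|_{-1}$. ∎

We shall also use the following bound. If $f_x$ is supported within distance $r$ of $x$, then
$$\Big\|\sum_x(f_x-Ef_x)\Big\|\le C(rN)^{1/2}\max_x\|f_x\|.\tag{4.1}$$

For $f$ supported in $\Lambda_r=[-r,r]$, let $f^{(r)}$ be its conditional expectation given the number of particles in $\Lambda_r$. Define
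$$e=\frac{\lambda_m}{m'}\sum_{x=1}^{m'}\tau_{-x}F .$$
The next lemma is the dyadic block scheme of [13], written in divergence form.

**Lemma 4.3.** *There are functions $V_b,V_b'$ supported in $\Lambda_s$, indexed by its nearest-neighbor bonds, such that*
$$\hat j=\hat j^{(s)}+\sum_b\nabla_bV_b,\qquad\sum_b\|V_b\|\le C\log N,\qquad\|\hat j^{(s)}\|\le Cs^{-3/2},$$
$$e=e^{(s)}+\sum_b\nabla_bV'_b,\qquad\sum_b\|V'_b\|=\delta_N,\qquad\|e^{(s)}\|\le(m')^{1/2}s^{-2}.$$
*The $V_b$ and $\hat j^{(s)}$ have bounded degree, and $e^{(s)}$ has no component of degree at most three.*

*Proof.* The spectral gap of symmetric exclusion in $\Lambda_r$ is at least $cr^{-2}$, for any number of particles [22]. If $f^{(r)}=0$, solve $-\sum_{b\subset\Lambda_r}\nabla_bu=f$ and put $V_b=\frac12\nabla_bu$. Then $f=\sum_b\nabla_bV_b$ and $\sum_b\|V_b\|\le Cr^{3/2}\|f\|$. This construction preserves degrees.

The kernel of $f^{(r)}$ is obtained by symmetrization. Therefore
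$$\|f^{(r)}\|^2=\sum_n\sigma_n(f)^2\binom{|\Lambda_r|}n^{-1}.$$
This gives $\|\hat j^{(r)}\|\le Cr^{-3/2}$.

The translates of $F$ are orthogonal, so $\|e\|=\delta_N(m')^{-3/2}$ by (3.6). Also $\sigma_n(e)=0$ for $n\le3$, and $\sigma_n(e)^2$ is at most $\binom{|\Lambda_{m'}|}n$ times the squared norm of the degree $n$ part. Hence $\|e^{(r)}\|\le\delta_N(m')^{1/2}r^{-2}$ for $r\ge m'$. In both cases, we now telescope over dyadic $r$ up to $s$. ∎

If $f=\sum_b\nabla_bV_b$ and $\Psi_x$ are any functions, the product rule gives $\sum_x\Psi_x\tau_xf=T_1+T_2$, where $ET_1=0$ and
$$\|T_1\|_{-1}\le\sum_b\Big(\sum_x\|\Psi_x(\eta^{b+x})\,\tau_xV_b\|^2\Big)^{1/2},\qquad T_2=\sum_{x,b}(\nabla_{b+x}\Psi_x)\,\tau_xV_b .\tag{4.2}$$

### 4.3. Corrected modes

Let $\widetilde X_k=X_k-ikF_k$. By (3.6) and $|k|m'\le1$,
$$\|F_k\|\le m',\qquad\mathcal D(F_k)\le C\log^2N,\qquad\|\nabla_bF_k\|\le CN^{-1/2}\log N .\tag{4.3}$$

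**Lemma 4.4.** *We have $\langle X_k,\mathcal L\widetilde X_k\rangle=-\mu k^2+O(|k|^3m')$, and*
$$\big\|\mathcal L\widetilde X_k+\mu k^2X_k+ik(\beta Q_{m,k}+e_k)\big\|_{-1}\prec N^{-1}.$$

*Proof.* We may assume $k\neq0$. The conservation law gives
$$\mathcal LX_k=(e^{-ik}-1)\hat j_k+v(e^{-ik}-1+ik)X_k,\tag{4.4}$$
and similarly for $\mathcal L^*$. Moreover, $\langle X_k,\mathcal LX_k\rangle=-d_0k^2+O(|k|^3)$. Therefore
$$\langle X_k,\mathcal L\widetilde X_k\rangle=\langle X_k,\mathcal LX_k\rangle-ik\langle\mathcal L^*X_k,F_k\rangle=-k^2\big(d_0-\langle\!\langle\hat j^*,F\rangle\!\rangle\big)+O(|k|^3m').$$
This is the first claim. In view of (3.8), it also settles the degree one part of the second.

For the higher degrees, let $W^-$ be the operator of Lemma 5.1, which records the displacement of the leftmost point. That displacement is bounded, and $(\tau_yf)_k=e^{iky}f_k$. Expanding this phase,
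$$\mathcal LF_k=[LF]_k+ik(W^-+v)F_k+O(k^2m')\qquad\text{in }L^2 .$$
Up to a negligible error, $[LF]=\lambda_mF-[\hat j]+\beta[q_m]$.

Consider the differences $[\hat j]_k-\hat j_k$, $[q_m]_k-(q_m)_k$ and $\lambda_mF_k-e_k$. Each has norm $O(|k|)$ and is carried by sets of diameter at most $m'$. By Lemma 3.1(a), its part of degree at least two has $\|\cdot\|_{-1}$ norm at most $C|k|(m'N)^{1/2}$. After multiplication by $k$, these errors are admissible. So is the error $k^2\hat j_k$ from (4.4).

It remains to estimate $k^2(W^-+v)F_k$ against a function $g$ with $\|g\|_1\le1$ and no component of degree at most one. We may multiply the kernel of $g$ by a smooth cutoff at diameter of order $m'$. By Lemma 3.1(a), the result $g'$ satisfies
$$\|g'\|\le C(m'N)^{1/2},\qquad\|g'\|_{1,(m')^{-2}}\le C(N/m')^{1/2}.$$
Lemma 5.1 with $r=m'$, together with (4.3), gives
$$|\langle g',(W^-+v)F_k\rangle|\le C(\log N)^{3/2}(m'N)^{1/2}\prec N .$$
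This error is admissible as well. Finally, use (3.8). ∎

### 4.4. Proof of Theorem 3.5

Define
$$\widetilde G=G-\sum_kikF_k\,\partial_kG .$$
By Lemma 4.2 and (4.3), $\|\widetilde G-G\|\prec1$.

*Step 1: Taylor expansion.* Let $\Gamma(f,g)=\sum_bc^a_b\nabla_bf\,\nabla_bg$. Since $|\nabla_bX_k|\le Z^CN^{-3/2}$,
$$\mathcal L\widetilde G=\sum_k\partial_kG\ \mathcal L\widetilde X_k+\sum_{k,l}\partial_k\partial_lG\ C_{kl}+\text{remainder},\tag{4.5}$$
where
$$C_{kl}=\tfrac12\Gamma(X_k,X_l)-ik\big(F_k\,\mathcal LX_l+\Gamma(F_k,X_l)\big).$$
The remainder has three parts:

- The third-order terms in $\mathcal LG$ have norm at most $Z^CN^{-7/2}$.
- The second-order terms in $k\Gamma(F_k,\partial_kG)$ have norm at most $Z^CN^{-7/2}$, by (4.3).
- The second-order terms in $kF_k\,\mathcal L\partial_kG$ have norm at most $Z^Cm'N^{-3}$.

All three are admissible.

*Step 2: the mean of $C_{kl}$.* It vanishes unless $k+l=0$. By stationarity, $E[f\mathcal Lg+g\mathcal Lf+\Gamma(f,g)]=0$ for the functions at hand. Hence, by Lemma 4.4,
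$$EC_{k,-k}+EC_{-k,k}=-2\operatorname{Re}\langle X_k,\mathcal L\widetilde X_k\rangle=2\mu k^2+O(|k|^3m').$$

*Step 3: the fluctuations of $C_{kl}$.* We claim that $\|C_{kl}-EC_{kl}\|_{-1}\prec N^{-1}$. For the two terms involving $\Gamma$, this follows from (4.1) and (4.3). By (4.4), it remains to prove
$$\|F_k\hat j_l-E[F_k\hat j_l]\|_{-1}\prec N .$$

Use Lemma 4.3. The contribution of $\hat j^{(s)}$ has $L^2$ norm at most $(\log N)^Cm'/s\prec1$. For the divergence part, apply (4.2) with $\Psi_x=N^{-1/2}e^{-ilx}F_k$. Lemma 4.2 gives
$$\|T_1\|_{-1}\le(\log N)^Cm'\prec N .$$
The function $T_2$ is a sum over $x$ of functions supported within distance $Cs$ of $x$, each of norm at most $N^{-1}(\log N)^C$. So $\|T_2-ET_2\|\prec1$ by (4.1). This proves the claim.

Insert Steps 2 and 3 and Lemma 4.4 in (4.5), and use Lemma 4.2. Up to admissible errors,
$$\mathcal L\widetilde G=\mu\mathsf L_0G+\beta\mathsf AG-\sum_kik\,e_k\,\partial_kG .$$

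*Step 4: the last term.* We have $\|(e^{(s)})_k\|\le C(m')^{1/2}s^{-3/2}\prec N^{-1}$, so $e^{(s)}$ contributes an admissible error. For $f=e-e^{(s)}$, apply (4.2) with
$$\Psi_x=-N^{-1/2}\sum_kik\,e^{-ikx}\partial_kG .$$
By Parseval's identity and (3.7), $\sum_x\|\Psi_x\|^2\le C|G|_1^2$. Lemmas 4.2 and 4.3 now give
$$\|T_1\|_{-1}\le(\log N)^C|G|_1\sum_b\|V_b'\|+\text{negligible}=\delta_N|G|_1 .$$
No power of $Z$ is lost in this estimate.

In $T_2$, expand $\nabla_{b+x}\partial_kG$ to first order. The Taylor error has norm at most $Z^CN^{-7/2}$. The main term is
$$-\sum_{k,l}ik\,\partial_k\partial_lG\cdot N^{-1/2}\sum_{x,b}e^{-ikx}(\nabla_{b+x}X_l)\,\tau_xV'_b .$$
The last factor has mean $E[X_lf_k]$, which is zero because $f$ has no component of degree one. By (4.1), its norm is at most $C|l|(s/N)^{1/2}\prec N^{-1}$. Thus $T_2$ is admissible.

Taking $\kappa'$ large, and recalling Lemma 4.1, we obtain the theorem. ∎

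## 5. Locality and decay of correctors

### 5.1. The edge estimate

For nonempty finite sets, put $L(A',A)=\langle\xi_{A'},L\xi_A\rangle$, and define
$$W^+(A',A)=(\max A'-\max A)\,L(A',A),\qquad W^-(A',A)=(\min A'-\min A)\,L(A',A).$$

**Lemma 5.1.** *The matrices $W^\pm$ have bounded entries, with boundedly many nonzero ones in each row and column. The corresponding displacements are bounded. For $r\ge2$ and mean-zero $f,g$,*
$$|\langle f,(W^\pm+v)g\rangle|\le C\sqrt{\log r}\,\big(\|f\|\,\|g\|_{1,r^{-2}}+\|f\|_{1,r^{-2}}\,\|g\|\big).\tag{5.1}$$
*The same holds in $\mathcal H$, and on a ring for kernels of diameter at most $N/10$.*

*Proof.* We treat $W^+$; the other case is identical. Let $r_0=4R$.

*Step 1: structure of $W^+$.* Suppose $\max A'>\max A=y$. The term $c^a_b\nabla_b\xi_A$ has a component along $\xi_{A'}$ only if $b$ meets $A$ and the term involves a site beyond $y$. It then acts only in $(y-r_0,y+r_0)$. If $\max A'<\max A$, apply this observation to $L(A',A)=L^*(A,A')$.

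In both cases, let $y$ be the smaller of the two maxima. The sets agree on $(-\infty,y-r_0]$, and the matrix entry depends only on their nonempty parts in $(y-r_0,y+r_0)$. This proves the first assertions.

For nonempty $B\subset(-r_0,r_0)$, define the vector
$$f_B=\big(f(A_0\cup(B+y))\big)_{y\in\mathbb Z,\ A_0\subset(-\infty,y-r_0]}.$$
Then
$$\langle f,W^+g\rangle=\sum_{B',B}W^+(B',B)\,\langle f_{B'},g_B\rangle,\tag{5.2}$$
where the finite sum is over pairs with $\min(\max B,\max B')=0$.

*Step 2: trace bounds.* We have $\|f_B\|\le\|f\|$, and

- (i) $\|f_B-f_{B'}\|^2\le C\mathcal D(f)$ if $|B|=|B'|$;
- (ii) $\|f_B\|^2\le C\|f\|\,\mathcal D(f)^{1/2}$ if $|B|\ge2$;
- (iii) $\|f_B\|^2\le C\log r\,\|f\|_{1,r^{-2}}^2$ if $|B|\ge3$.

For (i), connect $B$ to $B'$ by boundedly many exchanges. For (ii), move the last point to the right, as in Lemma 3.1(a). For (iii), move the last two points. Their gaps range over $\mathbb N^2$, where the value at a fixed point satisfies
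$$|u|^2\le C\log r\,\big(\|\nabla u\|^2+r^{-2}\|u\|^2\big).$$
In (ii) and (iii), the frozen points determine $(y,A_0)$, so the bounds can be summed. The moving points go into empty space. For this reason the constants do not depend on the degree of $f$.

*Step 3: cancellation.* Terms of (5.2) in which one set has at least three points are bounded by (iii). Those in which both have two points are bounded by (ii).

In the remaining terms, use (i) to replace $B$ and $B'$ by fixed sets of the same sizes. For $|B|=1$ and $|B'|=n\in\{1,2\}$, the coefficients add up to
$$\sum_{|A'|=n}(\max A')\,L(A',\{0\})=-\sigma_n(j),$$
because $L\xi_0=\tau_{-1}j-j$. By (3.1), this is $-v$ for $n=1$ and zero for $n=2$. For $|B|=2$ and $|B'|=1$, the total is zero by the same computation for $L^*$.

We are left with $-v\langle f_{\{0\}},g_{\{0\}}\rangle$. This differs from $-v\langle f,g\rangle$ only through sets whose last two points are within distance $r_0$. These are covered by (ii), and (5.1) follows.

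For $\mathcal H$, apply (5.1) to long sums of translates. On the ring, the same proof applies, since the moving points leave the support of the kernel before they wrap around. ∎

### 5.2. Proof of Proposition 3.2

We may suppose that $f$ has mean zero. Let $g_t$ have kernel $e^{\max A/r}(P_tf)(A)$. For fixed $t$, the function $P_tf$ is approximated superexponentially fast by local functions [18], which justifies the next computation.

By the first part of Lemma 5.1, conjugating $L$ with the weight gives $L+r^{-1}W^+$, up to an operator of norm $O(r^{-2})$. So (5.1) gives
$$\frac12\frac d{dt}\|g_t\|^2\le-c\,\mathcal D(g_t)-\frac vr\|g_t\|^2+\frac{C\sqrt{\log r}}r\|g_t\|\,\|g_t\|_{1,r^{-2}}\le\Big(-\frac vr+\frac{C\log r}{r^2}\Big)\|g_t\|^2 .$$
For $t\le r^2$, the part of $P_tf$ with $\max A>-vt+y$ therefore has norm at most $Cr^Ce^{-y/r}$. The left edge is treated in the same way, and (3.4) follows.

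Next, let $y=r\log^2r$ and $u_t=\Pi_{t,y}P_tf$. The commutator of $\Pi_{t,y}$ with $L$ has norm at most $Cy$. It annihilates functions supported at distance $r_0$ inside the window. By (3.4), $\partial_tu_t-Lu_t$ is negligible, and so are the jumps of $u_t$ when the window moves. These errors are local functions which fit on the ring. Duhamel's formula on the ring gives the second claim.

For (3.5), take $r=x/(4\log^2x)$ and split $R_\lambda f=\int_0^\infty e^{-\lambda t}P_tf\,dt$ at time $r^2$. The later part has norm at most $\lambda^{-1}e^{-\lambda r^2}\|f\|$ in $\mathcal H$. For the earlier part, sum (3.4) over dyadic windows $y\ge x/2$, using that a function supported on $2y+1$ sites has $\mathcal H$ norm at most $C\sqrt y$ times its $L^2$ norm. Both parts are $O(x^{-\omega})\|f\|$. ∎

### 5.3. Proof of Proposition 3.3

In this proof, $\lambda=\lambda_m$ and $F=R_\lambda w_m$ is not truncated. It has no component of degree one, and decays rapidly in the diameter by (3.5). Put $\mathcal E=\|F\|_{1,\lambda}^2$, so that $\mathcal E\le C\log^2m$.

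With $r_i=2^im$, and sums over sets modulo translation, define
$$\mathcal E_i=\sum_{r_i\le\mathsf d(A)<r_{i+1}}\Big(\sum_x|F(A^{x,x+1})-F(A)|^2+1_{|A|\ge4}\,r_i^{-2}|F(A)|^2\Big),$$
$$\mathcal T_i=\sum_{i'\ge i}\mathcal E_{i'}+\lambda\|1_{\mathsf d\ge r_i}F\|^2 .$$
By Lemma 3.1(b), $\mathcal T_0\le C\mathcal E$. Fix $i\ge3$ with $r=r_i\le mZ_m^{1/2}$, and let $\bar{\mathcal E}=\sum_{|i'-i|\le3}\mathcal E_{i'}$.

*Step 1: removing the conserved parts.* For $n=2,3$, let $\bar F_n$ be the average of $F$ over the $n$-point sets with $r/4\le\mathsf d<8r$. Let $\bar F$ be the kernel equal to $\bar F_n$ on all sets of degree $n\in\{2,3\}$, and to zero in the other degrees. Put $G=F-\bar F$.

Apply the Poincaré inequality on an interval in degree two, and on a trapezoid in degree three. The higher degrees are included in the definition of $\mathcal E_i$. We obtain
$$r^{-2}\|1_{r/4\le\mathsf d<8r}G\|^2\le C\bar{\mathcal E}.\tag{5.3}$$

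Pairing with $\bar F$ is a combination of $\sigma_2$ and $\sigma_3$. So $\bar F$ is orthogonal to $w_m$, and to $Lf$ for every rapidly decaying $f$. Likewise $L\bar F=0$ entrywise.

*Step 2: a cutoff estimate.* Let $\psi$ be a smooth nondecreasing function, zero on $[0,1]$ and one on $[2,\infty)$. We write $\psi$ also for the multiplier $\psi(\mathsf d/r)$. The kernels
$$H_1=\psi G+\bar F=\psi F+(1-\psi)\bar F,\qquad H_2=\psi^2G+\bar F$$
decay rapidly. Since $w_m$ has diameter at most $m$, we have $\langle\!\langle H_2,w_m\rangle\!\rangle=0$. Pair $(\lambda-L)F=w_m$ with $H_2$ and use Step 1. This gives
$$\lambda\langle\!\langle H_2,F\rangle\!\rangle+\mathcal D_S(H_1)=\langle\!\langle\psi G,(\psi L-L\psi)G\rangle\!\rangle .\tag{5.4}$$

By Taylor's formula and Lemma 5.1,
$$\psi L-L\psi=r^{-1}\psi'(\mathsf d/r)\,(W^+-W^-)+O(r^{-2}).$$
The error is a bounded operator carried by diameters between $r/2$ and $4r$. We may therefore multiply $G$ on the right of (5.4) by a smooth cutoff which equals one there, and is supported in the range of (5.3). Now write $W^+-W^-=(W^++v)-(W^-+v)$. By (5.1) and (5.3), the right side of (5.4) is at most $C\sqrt{\log m}\,\bar{\mathcal E}$.

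On the left, $H_1=F$ for $\mathsf d\ge2r$. Applying Lemma 3.1(b) to the part of $H_1$ of degree at least four,
$$\mathcal D_S(H_1)\ge c\sum_{i'\ge i+2}\mathcal E_{i'} .$$
Also, by Lemma 3.1(a),
$$\lambda\langle\!\langle H_2,F\rangle\!\rangle\ge\lambda\|\psi F\|^2-C\lambda\|1_{\mathsf d\le8r}F\|^2\ge\lambda\|\psi F\|^2-Cr\lambda^{1/2}\mathcal E .$$
Since $r\lambda^{1/2}\le Z_m^{-1/2}$, we conclude that
$$\mathcal T_{i+4}\le C\sqrt{\log m}\,(\mathcal T_{i-3}-\mathcal T_{i+4})+CZ_m^{-1/2}\mathcal E .$$

*Step 3: iteration.* Rearranging,
$$\mathcal T_{i+4}\le\Big(1-\frac c{\sqrt{\log m}}\Big)\mathcal T_{i-3}+\frac{CZ_m^{-1/2}}{\sqrt{\log m}}\,\mathcal E .$$
This can be iterated a number of times proportional to $\log Z_m=(\log m)^{3/5}$. For an index $i$ with $r_i$ of order $mZ_m^{1/2}$, we get
$$\mathcal T_i\le C\big(e^{-c(\log m)^{1/10}}+Z_m^{-1/2}\big)\mathcal E=\delta_m .$$
Finally, by Lemma 3.1(a),
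$$\lambda\|F\|^2\le\mathcal T_i+\lambda\|1_{\mathsf d\le r_i}F\|^2\le\mathcal T_i+CZ_m^{-1/2}\mathcal E=\delta_m .\qquad∎$$
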